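\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\codim}{\mathrm{codim}\,}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{A Lindeberg Principle for Polytopes\\ and its Applications in Derandomization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Lindeberg principle for polytopes in which the cost of accuracy
$\delta$ is polylogarithmic in $1/\delta$. Take ${\rm polylog}(m/\delta)$
independent random vectors, each sharing its first ${\rm polylog}(m/\delta)$
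moments with the standard Gaussian. A suitably weighted sum of them gives every
polytope with $m$ facets its Gaussian probability, up to an error $\delta$.
Nothing is assumed about the dimension $n$ or the angles between facets. We
deduce an explicit pseudorandom generator for polytopes in Gaussian space with
seed length $O(\log n+\log^{12}(m/\delta))$. Earlier generators required a seed
polynomial in $m$ or in $1/\delta$. In particular, Gaussian volumes of polytopes
and expected maxima of Gaussian processes can be computed deterministically, to
inverse polynomial accuracy, in quasi-polynomial time.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many probabilities hardly change when the underlying distribution is replaced by
another one with the same low order moments. The most familiar case is that of a
halfspace. If $U_1,\dots,U_n$ are independent uniform signs, then
\[
\prob\Big\{\frac{1}{\sqrt n}\sum_{i=1}^nU_i\le b\Big\}=\Phi(b)+O(n^{-1/2}),
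\]
where $\Phi$ is the standard normal distribution function. Lindeberg's approach
to such statements is to exchange the summands one at a time. Korada and
Montanari \cite{KM}, building on Chatterjee \cite{Cha}, used it to replace dense
random systems by sparse ones in communications and statistical learning.

Derandomization calls for a replacement of a different kind, in which the new
distribution must be generated from very few random bits. By a \emph{polytope
with $m$ constraints} we mean a set, possibly unbounded, of the form
\begin{equation}\label{eq:polytope}
P=\big\{x\in\R^n:\ \ip{a_l}{x}\le b_l\ \text{ for } l=1,\dots,m\big\}.
\end{equation}
Let $\gamma$ be the standard Gaussian measure on $\R^n$. A random vector $X$
\emph{$\delta$-fools} these polytopes if $|\prob\{X\in P\}-\gamma(P)|\le\delta$
for all of them. A \emph{pseudorandom generator} is an efficiently computable map
that turns $s$ uniform bits, the seed, into such a vector. A sampling argument
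shows that $s=O(\log(nm/\delta))$ suffices if efficiency is not required.

For a single halfspace, nearly optimal generators are known \cite{KoMe,GKM}. For
many halfspaces there are two lines of work. Gopalan, O'Donnell, Wu and Zuckerman
\cite{GOWZ} obtained seed length $O((m\log(m/\delta)+\log n)\log(m/\delta))$,
which is polylogarithmic in $1/\delta$ but linear in $m$. Harsha, Klivans and
Meka \cite{HKM} combined the generator of \cite{MZ} with a Lindeberg argument and
obtained $\poly(\log m,1/\delta)\log n$. Chattopadhyay, De and Servedio
\cite{CDS} improved this to $O(\log n)+\poly(\log m,1/\delta)$, and O'Donnell,
Servedio and Tan \cite{OST} reached $\poly(\log m,1/\delta)\log n$ on the Boolean
cube. These bounds are polylogarithmic in $m$ but polynomial in $1/\delta$. For
$m=n$ and $\delta=1/n$, none of the bounds just listed is smaller than $n$.

Whether the seed can be polylogarithmic in $m$ and $1/\delta$ at the same time
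has, to our knowledge, remained open. In this paper we show that it can in
Gaussian space. The analogous question for arbitrary polytopes on the Boolean
cube is not settled here.

\subsection{Lindeberg Principle}

We begin by recalling the principle in its usual form.

\begin{theorem}[Lindeberg Principle, \cite{Cha}]\label{thm:classical}
Let $U,V\in\R^n$ each have independent coordinates, with $\E U_i=\E V_i$,
$\E U_i^2=\E V_i^2$ and $\E|U_i|^3+\E|V_i|^3\le M$ for all $i$. If $f$ is three
times continuously differentiable and $|\partial_i^3f|\le L$ for all $i$, then
$|\E f(U)-\E f(V)|\le nLM/6$.
\end{theorem}

The indicator of a polytope is not smooth, and the standard remedy is to mollify
it. Mollifying at scale $\eta$ introduces an error of order $\eta$ and makes the
$k$-th derivative of order $\eta^{-k}$. This is the source of the factor
$\poly(1/\delta)$ in \cite{HKM,OST}.

We avoid mollification by combining two ideas. The first is due to Kane
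\cite{Kane14,Kane15}, who used it for polynomial threshold functions: if the
summands have geometrically decreasing weights, then those not yet exchanged
provide Gaussian smoothing at no cost. The function to be expanded is then
\[
g_P(x)=\prob\{x+Z\in P\},\qquad Z\sim\gamma .
\]
The second is the refinement of Theorem \ref{thm:classical} on which \cite{KM}
rests: the Taylor remainder need only be small on average.

Such a refinement is needed because the numbers $\ip{a_l}{y}$ do not control the
higher derivatives of $g_P$ in the direction $y$. This is already seen with two
nearly parallel facets. We use instead the following seminorm. Write $|\cdot|$ for
the Euclidean norm, $\Pi_V$ for the orthogonal projection on $V$,
$V_I=\spn\{a_l:l\in I\}$ and $W=\spn\{a_1,\dots,a_m\}$, and set
\begin{equation}\label{eq:norm}
\|y\|_K=\max\Big\{\max_{|I|\le K}|\Pi_{V_I}y|,\ \ m^{-1/2}|\Pi_Wy|\Big\}.
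\end{equation}
For Gaussian $y$ this is typically $O(\sqrt{K\log m})$, whatever the normals are.

\begin{theorem}[Derivatives of the Gaussian Measure of a Polytope]\label{thm:derivative}
There are absolute constants $C_0,C_*\ge1$ with the following property. Let
$m\ge2$, $k\ge1$ and $u=\lceil C_0k\log(mk)\rceil$. For every polytope $P$ with
$m$ constraints and all $x,y\in\R^n$,
\[
|\partial_y^k g_P(x)|\le\big(C_*\,k\,u\,\|y\|_{2u}\big)^k .
\]
\end{theorem}

For $k=1$ a sharper bound follows from Nazarov's inequality \cite{Naz,KOS}.
Bounds of higher order are known when the normals are orthogonal or their Gram
matrix is well conditioned \cite{Ben,FK,CCKo}. Fang, Koike, Liu and Zhao
\cite{FKLZ} treat orders up to three by applying the divergence theorem on faces,
under a nondegeneracy condition on triples of normals. We also integrate by parts
on faces. What removes the nondegeneracy condition is a cancellation: the
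resulting sums over faces are dominated by positive sums, and these appear as the
leading terms of $\int(-\Delta)^k\varphi=0$, where $\varphi$ is the Gaussian
density, once the integral is split into $m+1$ polytopes. At first order this is
close to the bound on the convex influence of a polytope in \cite{DNS}. The
splitting, by first violated constraint, is a standard one; see for instance
\cite{KaneAS}.

Say that a random vector $Y\in\R^n$ \emph{matches $r$ moments} if
$\E\,p(Y)=\E\,p(Z)$ for every polynomial $p$ of degree at most $r$. Our main
result is proved, along with Theorem \ref{thm:derivative}, in Section
\ref{sec:proof1}.

\begin{theorem}[Lindeberg Principle for Polytopes]\label{thm:main}
Let $m\ge2$, $\delta\in(0,1/2]$ and $\lambda=\log(m/\delta)$. There are integers
$r=O(\lambda^3)$ and $T=O(\lambda^8)$ and a number $\varepsilon\in(0,1/2]$,
explicit functions of $m$ and $\delta$, such that the following holds in every
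dimension $n$. If $Y_1,\dots,Y_T$ are independent and each matches $r$ moments,
then
\begin{equation}\label{eq:X}
X=\varepsilon\sum_{j=1}^T(1-\varepsilon^2)^{(j-1)/2}\,Y_j
\end{equation}
$\delta$-fools all polytopes with $m$ constraints.
\end{theorem}

\section{Applications}\label{sec:applications}

We now apply Theorem \ref{thm:main} to the construction of pseudorandom
generators, to deterministic Gaussian integration, and to a counting problem.
Only statements appear here; the proofs are in Section \ref{sec:proof2}.
Throughout, $m\ge2$ and $\delta\in(0,1/2]$. Inputs to algorithms are rational and
$N$ is their total bit length. Implied constants, and constants denoted by $C$,
are absolute. We have not tried to optimize the exponents.

\subsection{Pseudorandom generators for polytopes}

A vector with $r$-wise independent standard normal coordinates matches $r$
moments, and can be approximated using few random bits. Combining this with
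Theorem \ref{thm:main}, and with a dimension reduction step in the manner of
\cite{CDS}, answers the question raised in the introduction.

\begin{theorem}[Generator for Gaussian Polytopes]\label{thm:prg}
For all $n,m,\delta$ there is a map $\mathcal{G}:\{0,1\}^s\to\mathbb{Q}^n$,
computable in time $\poly(n,m,1/\delta)$, with
\[
s=O\big(\log n+\log^{12}(m/\delta)\big),
\]
whose output on a uniform seed $\delta$-fools all polytopes with $m$ constraints.
\end{theorem}

Since small errors are now cheap, they can be summed. For example, a linear
decision tree with $M$ leaves partitions space into $M$ polytopes, some of whose
inequalities are strict. Strict inequalities are covered by a limiting argument,
so such trees are fooled with seed length $O(\log n+\log^{12}(M/\delta))$.

\subsection{Gaussian volumes and maxima of Gaussian processes}

Computing $\gamma(P)$ amounts to evaluating a multivariate normal distribution
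function with an arbitrary, possibly singular, covariance. Monte Carlo sampling
achieves additive error $\delta$ in time polynomial in $1/\delta$. The
deterministic algorithms that follow from \cite{GOWZ,HKM,CDS} take time
exponential in a power of $m$ or of $1/\delta$. A closely related quantity is the
expected maximum of a Gaussian process, for which Meka \cite{Meka} gave a
deterministic approximation scheme running in time $\poly(N)\,m^{\poly(1/\delta)}$.

\begin{corollary}[Deterministic Gaussian Integration]\label{cor:integration}
Each of the following can be computed deterministically in time
$\poly(N)\exp\{O(\log^{12}(m/\delta))\}$:
\begin{enumerate}
\item[(a)] the measure $\gamma(P)$ of a polytope with $m$ constraints, with
additive error $\delta$;
\item[(b)] the expectation $\E\max_{l\le m}\ip{a_l}{Z}$, with relative error
$\delta$.
\end{enumerate}
\end{corollary}

\subsection{Counting solutions of dense integer programs}

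When no coefficient of any constraint is dominant, the fraction of Boolean points
in $P$ is close to $\gamma(P)$ \cite{HKM,CCK}. The error in this approximation is
inverse polynomial, but the quasi-polynomial algorithms of \cite{HKM,OST} only
guarantee inverse polylogarithmic accuracy. Corollary \ref{cor:integration} closes
this gap.

\begin{corollary}[Dense Integer Programs]\label{cor:counting}
Suppose that the normals in \eqref{eq:polytope} are nonzero and satisfy
$|a_{li}|\le\kappa|a_l|/\sqrt n$ for all $l,i$. Then the fraction of points of
$\{+1,-1\}^n$ that lie in $P$ can be computed deterministically, with additive
error $C(\kappa^6\log^7m/n)^{1/8}$, in time $\poly(N)\exp\{O(\log^{12}(mn))\}$.
\end{corollary}

\section{Proofs of Theorems \ref{thm:derivative} and \ref{thm:main}}\label{sec:proof1}

A constraint with $a_l=0$ is vacuous or infeasible, and repeating a constraint
does not change $P$. We may therefore assume that all normals are nonzero. In
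Sections \ref{sec:faces} to \ref{sec:flags} we fix $k$ and $u$ as in Theorem
\ref{thm:derivative}, with $C_0$ large enough that $u\ge2k$. We also assume
$n\le m$, and we let $Q\subseteq\R^n$ be a polytope with $m$ constraints and
nonempty interior.

\subsection{Gaussian integrals over faces}\label{sec:faces}

Faces are nonempty, and $Q$ is a face of itself. For a face $F$ and a Schwartz
function $h$, let $F[h]$ be the integral of $h$ over $F$ with respect to Lebesgue
measure on the affine hull of $F$. If $F$ is a point, this is the value of $h$
there. Let $\mu_F$ be the probability measure on $F$ with density proportional to
$\varphi$, and put
\[
\ell_F=-\log F[\varphi],\qquad c_F=\int x\,\mu_F({\rm d}x).
\]
The point $c_F$ lies in the relative interior of $F$. If $G$ is a facet of $F$,
let $\nu_{FG}$ be its outer unit normal within the affine hull of $F$, and let
\[
s(F,G)=\ip{c_G-c_F}{\nu_{FG}}>0
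\]
be the distance from $c_F$ to the affine hull of $G$.

We use three standard facts. A face $F$ has at most $m$ facets. Its normal space
$N_F$ is spanned by $\codim F$ of the vectors $a_l$. For each facet $G$ of $F$
there is an $l$ with $N_F+\R\nu_{FG}=N_F+\R a_l$.

\begin{lemma}\label{lem:gauss}
For every face $F$ we have $\ell_F\ge0$ and $|c_F|\le\sqrt{2\ell_F}$. In
particular $s(F,G)\le\sqrt{2\ell_F}+\sqrt{2\ell_G}$. Moreover, there is an
absolute constant $C_1\ge1$ such that, for all $v_1,\dots,v_j\in\R^n$,
\begin{equation}\label{eq:hermite}
\big|F[\partial_{v_1}\cdots\partial_{v_j}\varphi]\big|
\le F[\varphi]\,\big(C_1(\ell_F+j)\big)^{j/2}\prod_{p=1}^j|v_p| .
\end{equation}
\end{lemma}

\begin{proof}
The integral of any translate of $\varphi$ over an affine subspace is at most $1$.
Hence $\ell_F\ge0$. Since $e^{\ip{w}{x}}\varphi(x)=e^{|w|^2/2}\varphi(x-w)$, we
also get
\[
\int e^{\ip{w}{x}}\mu_F({\rm d}x)\le e^{\ell_F+|w|^2/2}.
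\]
Jensen's inequality with $w=c_F$ gives $|c_F|^2\le2\ell_F$. For a unit vector $v$,
Chernoff's bound gives
$\mu_F\{|\ip{v}{x}|\ge\sqrt{2\ell_F}+t\}\le2e^{-t^2/2}$ for $t\ge0$. The
$L^j(\mu_F)$ norm of $\ip{v}{x}$ is therefore at most $C\sqrt{\ell_F+j}$.
Finally, differentiating $\varphi(x-w)=\varphi(x)\,\E\,e^{\ip{w}{x+{\rm i}Z}}$ at
$w=0$, with $\ip{\cdot}{\cdot}$ extended bilinearly, gives
\[
\partial_{v_1}\cdots\partial_{v_j}\varphi(x)
=(-1)^j\varphi(x)\,\E\prod_{p=1}^j\ip{v_p}{x+{\rm i}Z}.
\]
Now \eqref{eq:hermite} follows from H\"older's inequality.
\end{proof}

\begin{definition}
A face $F$ is \emph{heavy} if $\ell_F\le u$, and \emph{light} otherwise.
\end{definition}

The next lemma says that a heavy face can be thin in only a few directions.

\begin{lemma}\label{lem:thin}
Let $F$ be a heavy face. There is a subspace $V\supseteq N_F$, spanned by at most
$\codim F+u$ of the vectors $a_l$, such that
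$|\Pi_{V^\perp}\nu_{FG}|\le6\,s(F,G)$ for every facet $G$ of $F$.
\end{lemma}

\begin{proof}
Start with $V=N_F$. As long as some facet $G$ violates the inequality, add
$\nu_{FG}$ to $V$. Suppose that $q\ge1$ facets $G_1,\dots,G_q$ are selected in
this way, and write $\nu_p=\nu_{FG_p}$ and $s_p=s(F,G_p)$. The affine functions
\[
w_p(x)=\ip{c_{G_p}-x}{\nu_p}/s_p,\qquad p=1,\dots,q,
\]
are nonnegative on $F$ and have mean $1$ under $\mu_F$. By Markov's inequality,
$w(x)$ lies in the simplex $\{w\ge0,\ \sum_pw_p\le2q\}$ with $\mu_F$-probability
at least $1/2$. This simplex has volume $(2q)^q/q!\le(2e)^q$.

On the affine hull of $F$, the function $\varphi$ is a standard Gaussian density
multiplied by a constant not exceeding $1$. Under that Gaussian law, the
covariance of $w(x)$ is the Gram matrix of the vectors $\nu_p/s_p$. By the
selection rule its determinant is at least $6^{2q}$, so the density of $w(x)$ is
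at most $(6\sqrt{2\pi})^{-q}$. It follows that
\[
\frac{e^{-u}}2\le\frac{F[\varphi]}2\le\Big(\frac{2e}{6\sqrt{2\pi}}\Big)^q\le e^{-q}.
\]
As $q$ and $u$ are integers, $q\le u$.
\end{proof}

\subsection{Integration by parts}\label{sec:ibp}

We will expand powers of two operators in the same way. Call $\cL$
\emph{admissible} for $Q$ if either $\cL=-\Delta$, or $\cL=\partial_y$ with
$|y|\le\sqrt m$ and $\|y\|_{2u}\le1/6$. The seminorm here is the one built from
the normals of $Q$. A \emph{Hermite function of order $d$} is a function
$D\varphi$, where $D$ is a homogeneous differential operator of order $d$ with
constant coefficients.

\begin{lemma}\label{lem:ibp}
Let $\cL$ be admissible and let $F$ be a heavy face with $\codim F<k$. There are
numbers $t(F,G)$ with $|t(F,G)|\le s(F,G)$, and a vector $v_F$ with
$|v_F|\le\sqrt{2u}$, such that for every Hermite function $h$ of order $d\le2k$,
\begin{equation}\label{eq:ibp}
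F[\cL h]=\sum_{G\text{ facet of }F}t(F,G)\,G[h]+F[\partial_{v_F}h]+\theta\,F[h],
\end{equation}
where $\theta=\theta(F,d)\in[0,3k]$. If $\cL=-\Delta$, then $t(F,G)=s(F,G)$.
\end{lemma}

\begin{proof}
Suppose first that $\cL=-\Delta$. Differentiating the identity
$-\Delta\varphi=n\varphi+\ip{x}{\nabla\varphi}$ a total of $d$ times gives
\[
-\Delta h=(n+d)h+\ip{x}{\nabla h}.
\]
The vector field $(x-c_F)h(x)$ is tangent to $F$, and
$\ip{x-c_F}{\nu_{FG}}=s(F,G)$ for $x\in G$. The divergence theorem on $F$ yields
\[
\sum_Gs(F,G)\,G[h]=F\big[(\dim F)\,h+\ip{x}{\nabla h}-\partial_{c_F}h\big].
\]
Together these give \eqref{eq:ibp} with $t=s$, $v_F=c_F$ and $\theta=\codim F+d$.
The bound on $v_F$ comes from Lemma \ref{lem:gauss}.

Suppose next that $\cL=\partial_y$. Take $V$ from Lemma \ref{lem:thin} and set
$v_F=\Pi_Vy$, so that $|v_F|\le1/6$. Since $V\supseteq N_F$, the vector $y-v_F$ is
tangent to $F$. The divergence theorem gives \eqref{eq:ibp} with $\theta=0$ and
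\[
t(F,G)=\ip{y-v_F}{\nu_{FG}}=\ip{y}{\Pi_{V^\perp}\nu_{FG}} .
\]
The vector $\Pi_{V^\perp}\nu_{FG}$ lies in $V+\R\nu_{FG}$, which is spanned by at
most $k+u\le2u$ normals. Hence $|t(F,G)|\le6\,s(F,G)\|y\|_{2u}\le s(F,G)$.
\end{proof}

A \emph{flag of length $i$} is a sequence $\bF=(F_0,\dots,F_i)$ in which $F_0=Q$
and each face is a facet of the preceding one. It is \emph{heavy} if all its faces
are heavy. Write $s(\bF)=\prod_{p=1}^is(F_{p-1},F_p)$, define $t(\bF)$ likewise,
and let
\[
A_i(Q)=\sum_{\bF\text{ heavy, of length }i}s(\bF)\,F_i[\varphi]\ \ge 0 .
\]

\begin{lemma}\label{lem:expansion}
Let $B=(3+2\sqrt{C_1})\,u$. If $C_0$ is large enough, then for every admissible
$\cL$ and every $1\le q\le k$,
\[
\Big|\,Q[\cL^q\varphi]-\sum_{\bF\text{ heavy, of length }q}t(\bF)\,F_q[\varphi]\,\Big|
\le\sum_{i=0}^{q-1}\binom qiB^{q-i}A_i(Q)+\frac1{m+1}.
\]
\end{lemma}

\begin{proof}
We expand $Q[\cL^q\varphi]$ into terms of the form
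\begin{equation}\label{eq:term}
w\cdot F[\cL^\rho\,\partial_{v_1}\cdots\partial_{v_j}\varphi],\qquad w\in\R,
\end{equation}
each attached to a flag ending at $F$. Whenever $F$ is heavy and $\rho\ge1$, we
apply \eqref{eq:ibp} with
$h=\cL^{\rho-1}\partial_{v_1}\cdots\partial_{v_j}\varphi$. This is allowed because
fewer than $k$ steps have been taken, so that $\codim F<k$ and $h$ has order at
most $2k$. All the operators involved commute. The term is thus replaced by at
most $m+2$ terms of the same form, with $\rho$ lowered by one. We call the step
leading to a new term a \emph{descent}, a \emph{shift} or a \emph{multiplication},
according to which of the three parts of \eqref{eq:ibp} it comes from. The
expansion stops when $\rho=0$ or $F$ is light. At most $(m+2)^k$ terms remain.

Consider first the remaining terms whose last face is heavy. They have $\rho=0$
and their flags are heavy. Those produced by $q$ descents form the sum on the left
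side of the lemma. For a heavy flag $\bF$ of length $i<q$, there are $\binom qi$
ways to place the descents among the $q$ steps. Each other step is a
multiplication, which costs a factor at most $3k$, or a shift. By
\eqref{eq:hermite} and $\ell_F+j\le2u$, each shift costs a factor at most
$\sqrt{2u}\sqrt{2C_1u}$. The terms attached to $\bF$ therefore contribute at most
\[
\binom qi\big(3k+2\sqrt{C_1}\,u\big)^{q-i}s(\bF)\,F_i[\varphi]
\le\binom qiB^{q-i}s(\bF)\,F_i[\varphi].
\]

Now consider a remaining term \eqref{eq:term} with $F$ light, and put
$\ell=\ell_F>u$. All earlier faces of its flag are heavy. By Lemmas
\ref{lem:gauss} and \ref{lem:ibp}, each step taken contributes a factor at most
$3\ell$ to $|w|\prod_p|v_p|$. The operator $\cL^\rho$ is either, up to sign, a sum
of $n^\rho\le m^\rho$ products of coordinate derivatives, or $\partial_y^\rho$ with
$|y|\le m$. The total order of differentiation is at most $2k$. So
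\eqref{eq:hermite} bounds the absolute value of the term by
\[
(3\ell)^k\,m^k\,(3C_1\ell)^k\,e^{-\ell}\le(9C_1mu^2)^k\,e^{-u},
\]
where we used that $\ell^{2k}e^{-\ell}$ decreases for $\ell\ge2k$. These terms
contribute at most $(9C_1m(m+2)u^2)^ke^{-u}$ in total. Since
$u=\lceil C_0k\log(mk)\rceil$, this is at most $1/(m+1)$ when $C_0$ is a large
enough absolute constant.
\end{proof}

\subsection{Summing over flags}\label{sec:flags}

There can be about $m^q$ flags of length $q$. Nevertheless their total weight is
small.

\begin{lemma}\label{lem:flags}
For $0\le q\le k$ we have $A_q(Q)\le(3kB)^q$.
\end{lemma}

\begin{proof}
Let $Q$ be given by the inequalities in \eqref{eq:polytope}. Put $Q_0=Q$ and, for
$1\le l\le m$,
\[
Q_l=\big\{x:\ \ip{a_j}{x}\le b_j\text{ for all }j<l,\quad\ip{a_l}{x}\ge b_l\big\}.
\]
Discard the sets with empty interior. The others are polytopes with at most $m$
constraints, and they partition $\R^n$ up to a null set. Let
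$\bar A_q=\sum_lA_q(Q_l)$, so that $\bar A_0\le1$. For $1\le q\le k$,
\[
\sum_lQ_l[(-\Delta)^q\varphi]=\int_{\R^n}(-\Delta)^q\varphi=0 .
\]
Apply Lemma \ref{lem:expansion} with $\cL=-\Delta$ to each $Q_l$. As $t=s$ for
this operator, the main term is exactly $A_q(Q_l)$. Summing over $l$ and using
$\binom qi\le k^{q-i}$, we obtain
\[
\bar A_q\le1+\sum_{i=0}^{q-1}(kB)^{q-i}\bar A_i .
\]
If $\bar A_i\le(3kB)^i$ for all $i<q$, the right side is at most
$(kB)^q(3^q+1)/2\le(3kB)^q$. By induction $\bar A_q\le(3kB)^q$, and
$A_q(Q)\le\bar A_q$ because all summands are nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:derivative}]
The function $g_P$ depends on $x$ only through $\Pi_Wx$. We may therefore replace
$\R^n$ by $W$, and then $n\le m$. Translating $P$, we may take $x=0$. If $P$ has
empty interior then $g_P\equiv0$, and if $y=0$ there is nothing to prove.
Otherwise rescale $y$ so that $\|y\|_{2u}=1/6$. Then $|y|\le\sqrt m$, and
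$\partial_y$ is admissible for $P$. Since $g_P(x)=\int_P\varphi(z-x)\,{\rm d}z$,
Lemmas \ref{lem:expansion} and \ref{lem:flags} give
\[
|\partial_y^kg_P(0)|=\big|P[\partial_y^k\varphi]\big|
\le1+\sum_{i=0}^k\binom kiB^{k-i}A_i(P)\le1+(B+3kB)^k\le(5kB)^k .
\]
This is the claim, with $C_*=30(3+2\sqrt{C_1})$.
\end{proof}

\subsection{The replacement argument}

The dimension $n$ is now arbitrary. We first exchange a single summand. Given
$k\ge1$ and the corresponding $u$, let $r$ be the smallest even integer with
$r\ge2u\log(m+1)$, and set
\[
\varepsilon=1/\lceil20e\,C_*u\sqrt r\,\rceil,\qquad\alpha=\sqrt{1-\varepsilon^2}.
\]
Note that $r\ge2u\ge k$ and $\alpha\ge1/2$.

\begin{lemma}\label{lem:step}
Let $Y$ match $r$ moments and be independent of $Z\sim\gamma$. For every polytope
$P$ with $m$ constraints,
$|\prob\{\varepsilon Y+\alpha Z\in P\}-\gamma(P)|\le2^{1-k}$.
\end{lemma}

\begin{proof}
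Let $f(y)=\prob\{\varepsilon y+\alpha Z\in P\}=g_{P/\alpha}(\varepsilon y/\alpha)$,
and let $p$ be its Taylor polynomial of degree $k-1$ at the origin. Theorem
\ref{thm:derivative} and $k!\ge(k/e)^k$ give
\[
|f(y)-p(y)|\le\big(2eC_*u\,\varepsilon\,\|y\|_{2u}\big)^k
\le\Big(\frac{\|y\|_{2u}}{10\sqrt r}\Big)^k .
\]
We bound this remainder on average. For a subspace $V$ of dimension $d$, the
function $|\Pi_Vy|^r$ is a polynomial of degree at most $r$, so
\[
\E|\Pi_VY|^r=d(d+2)\cdots(d+r-2)\le(d+r)^{r/2}.
\]
The inner maximum in \eqref{eq:norm} involves at most $(m+1)^{2u}\le e^r$
subspaces, each of dimension at most $r$. Also $\dim W\le m$. Therefore
\[
\E\|Y\|_{2u}^r\le e^r(2r)^{r/2}+(1+r)^{r/2}\le(5\sqrt r)^r .
\]
As $k\le r$, it follows that $\E|f(Y)-p(Y)|\le2^{-k}$. The same bound holds for a
standard Gaussian vector $Z'$ in place of $Y$. Finally $\E\,p(Y)=\E\,p(Z')$ and
$\E f(Z')=\gamma(P)$.
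\end{proof}

We also need to know that small perturbations do little harm. Fix an $m\times n$
matrix $A$ with unit rows. Call a random vector $U\in\R^m$ \emph{$\delta$-close}
if $|\prob\{U\le b\}-\prob\{AZ\le b\}|\le\delta$ for all $b\in\R^m$, where
inequalities are coordinatewise.

\begin{lemma}\label{lem:perturb}
If $U$ is $\delta$-close and $\prob\{\|U-U'\|_\infty>\eta\}\le\delta'$, then $U'$
is $(\delta+\delta'+m\eta)$-close.
\end{lemma}

\begin{proof}
The probability $\prob\{U'\le b\}$ lies between
$\prob\{U\le b-\eta{\bf1}\}-\delta'$ and $\prob\{U\le b+\eta{\bf1}\}+\delta'$.
Each coordinate of $AZ$ has density at most $1$, so moving $b$ by $\pm\eta{\bf1}$
changes $\prob\{AZ\le b\}$ by at most $m\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k=\lceil C_2\lambda\rceil$, with $C_2\ge1$ to be chosen. Let
$u,r,\varepsilon,\alpha$ be as above, and let
$T=\lceil3\varepsilon^{-2}\log(3m/\delta)\rceil$. Since $\log m\le k$, we have
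$u=O(k^2)$, $r=O(k^3)$, $\varepsilon^{-2}=O(k^7)$ and $T=O(k^8)$, with constants
that do not depend on $C_2$. We can thus fix $C_2$ so that
$T\,2^{1-k}\le\delta/3$.

Let $Z\sim\gamma$ be independent of the $Y_j$. For $0\le j\le T$ define
\[
X_j=\varepsilon\sum_{i=1}^j\alpha^{i-1}Y_i,\qquad H_j=X_j+\alpha^jZ .
\]
Then $H_0=Z$, and
\[
H_{j-1}=X_{j-1}+\alpha^{j-1}Z,\qquad
H_j=X_{j-1}+\alpha^{j-1}(\varepsilon Y_j+\alpha Z).
\]
Condition on $X_{j-1}$ and apply Lemma \ref{lem:step} to the polytope
$\alpha^{1-j}(P-X_{j-1})$. This gives
$|\prob\{H_j\in P\}-\prob\{H_{j-1}\in P\}|\le2^{1-k}$. Summing over $j$, we find
that $H_T$ fools all polytopes with $m$ constraints with error $\delta/3$.

It remains to drop the term $\alpha^TZ$. Normalize the $a_l$ to be unit vectors,
let $A$ have these as rows, and put $\eta=\delta/(3m)$. Since
$\alpha^{2T}\le e^{-\varepsilon^2T}\le\eta^3$, Chebyshev's inequality gives
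\[
\prob\{\|A(H_T-X)\|_\infty>\eta\}\le m\alpha^{2T}/\eta^2\le\delta/3 .
\]
By Lemma \ref{lem:perturb}, $AX$ is $\delta$-close.
\end{proof}

\section{Proofs of statements from Section \ref{sec:applications}}\label{sec:proof2}

We start with the generator, since both corollaries rely on it. As before,
$\lambda=\log(m/\delta)$.

\subsection{The generator}

\begin{proof}[Proof of Theorem \ref{thm:prg}]
We construct a generator with error $5\delta$, which is enough after rescaling
$\delta$. Let $d$ be the smallest power of $4$ with $d\ge2m^7/\delta^6$. We first
work in $\R^d$ and then lift to $\R^n$.

\medskip\noindent\emph{Step 1: a generator in $\R^d$.}
Let $r,T,\varepsilon$ be as in Theorem \ref{thm:main}, and let $J$ be an integer
with $2^J\ge d$. Evaluating a uniformly random polynomial of degree less than $r$
over $\mathbb{F}_{2^J}$ at $d$ distinct points produces $r$-wise independent
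uniform elements $M_1,\dots,M_d$ of $\{0,\dots,2^J-1\}$. This uses $rJ$ random
bits. For the analysis only, let $\xi_1,\dots,\xi_d$ be independent and uniform on
$[0,1]$, and independent of the $M_i$. The vector $Y$ with coordinates
\[
Y(i)=\Phi^{-1}\big(2^{-J}(M_i+\xi_i)\big)
\]
has $r$-wise independent standard normal entries, so it matches $r$ moments.

The generator computes instead a rational number $\widehat Y(i)$ within $2^{-J}$
of $\Phi^{-1}(2^{-J}(M_i+1/2))$. We have $|\widehat Y(i)|\le C\sqrt J$. Since
$(\Phi^{-1})'(p)\le C/\min(p,1-p)$, we also have
$|Y(i)-\widehat Y(i)|\le C2^{-J/2}$ outside an event of probability $C2^{-J/2}$.

Take $T$ independent copies of $(Y,\widehat Y)$. Let $X$ be the sum \eqref{eq:X}.
Let $\widehat X$ be the same sum formed from the vectors $\widehat Y_j$, with
weights rounded to rationals within $2^{-J}$. Then
\[
\prob\big\{|X-\widehat X|>CT\sqrt d\,2^{-J/2}\big\}\le CTd\,2^{-J/2}.
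\]
Some $J=O(\lambda)$ makes the threshold at most $\delta/m$ and the probability at
most $\delta$. By Theorem \ref{thm:main} and Lemma \ref{lem:perturb},
$\widehat X$ fools polytopes with $m$ constraints in $\R^d$ with error $3\delta$.
It uses $TrJ=O(\lambda^{12})$ random bits.

\medskip\noindent\emph{Step 2: lifting to $\R^n$.}
Let $S$ be a $d\times n$ matrix, independent of $\widehat X$, whose entries are
$4$-wise independent and uniform on $\{\pm d^{-1/2}\}$, as in \cite{AMS}. It
requires $O(\log(nd))$ random bits. The generator outputs $S^\top\widehat X$. Its
seed length and running time are as stated.

Let $P=\{x:Ax\le b\}$, where $A$ has unit rows. For fixed $S$, the set
$\{z:S^\top z\in P\}$ is a polytope with $m$ constraints in $\R^d$. Hence, with
$Z_d$ standard Gaussian in $\R^d$ and independent of $S$,
\[
\big|\prob\{S^\top\widehat X\in P\}-\prob\{S^\top Z_d\in P\}\big|\le3\delta .
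\]
Put $\Sigma=AA^\top$ and $\Sigma_S=AS^\top SA^\top$. By $4$-wise independence,
each entry of $\Sigma_S-\Sigma$ has mean zero and variance at most $2/d$. Writing
$\|\cdot\|_{\rm F}$ and $\|\cdot\|_*$ for the Frobenius and nuclear norms, we get
\[
\E\|\Sigma_S-\Sigma\|_*\le\sqrt m\;\E\|\Sigma_S-\Sigma\|_{\rm F}\le m^{3/2}\sqrt{2/d}.
\]
Let $Z_m$ be standard Gaussian in $\R^m$ and independent of $S$. Then
$U=\Sigma^{1/2}Z_m$ has the law of $AZ$, and $U'=\Sigma_S^{1/2}Z_m$ has the law of
$AS^\top Z_d$. The Powers--St{\o}rmer inequality \cite{PS} states that
$\|\Sigma_1^{1/2}-\Sigma_2^{1/2}\|_{\rm F}^2\le\|\Sigma_1-\Sigma_2\|_*$ for
positive semidefinite matrices. Therefore
\[
\prob\{\|U-U'\|_\infty>\delta/m\}\le(m/\delta)^2\,m^{3/2}\sqrt{2/d}\le\delta .
\]
Lemma \ref{lem:perturb} gives $|\prob\{S^\top Z_d\in P\}-\gamma(P)|\le2\delta$.
\end{proof}

\subsection{Gaussian integration}

\begin{proof}[Proof of Corollary \ref{cor:integration}]
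For (a), enumerate the $2^s$ seeds of the generator and return the fraction of
outputs that lie in $P$.

For (b), subtracting $a_1$ from every $a_l$ does not change the expectation, so
assume $a_1=0$. Let $M(x)=\max_l\ip{a_l}{x}\ge0$ and $R=\max_l|a_l|$. We may
suppose $R>0$. Then $\E M(Z)\ge R/\sqrt{2\pi}$. Choose a rational
$\tau\in[mR/\delta,\,2mR/\delta]$. Since $(w-\tau)_+\le w^2/(4\tau)$,
\[
0\le\E M(Z)-\E\min\{M(Z),\tau\}\le\frac{mR^2}{4\tau}\le\frac{\delta R}4 .
\]
We have $\min\{M,\tau\}=\int_0^\tau{\bf1}\{M>t\}\,{\rm d}t$, and each set
$\{M\le t\}$ is a polytope with $m$ constraints. Averaging $\min\{M,\tau\}$ over
the outputs of the generator with error $\delta^2/(16m)$ thus gives
$\E\min\{M(Z),\tau\}$ to within $\delta R/8$. The total error is at most
$3\delta R/8\le\delta\,\E M(Z)$.
\end{proof}

\subsection{Dense integer programs}

\begin{proof}[Proof of Corollary \ref{cor:counting}]
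By Corollary \ref{cor:integration} we can compute $\gamma(P)$ to within $1/(2n)$
in the stated time. Since $\kappa\ge1$, it suffices to show that, for $U$ uniform
on $\{+1,-1\}^n$,
\begin{equation}\label{eq:invariance}
|\prob\{U\in P\}-\gamma(P)|\le C(\kappa^6\log^7m/n)^{1/8}.
\end{equation}
Estimates of this form are known \cite{HKM,CCK}, and we recall the argument.
Normalize $|a_l|=1$, and let $P^t$ be the polytope obtained by adding $t$ to every
$b_l$. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on
$[2,\infty)$. For $\eta>0$ put $\beta=(\log m)/\eta$ and
\[
f(x)=\chi\Big(\frac1{\beta\eta}\log\sum_{l=1}^me^{\beta(\ip{a_l}{x}-b_l)}\Big).
\]
Then ${\bf1}_P\le f\le{\bf1}_{P^{2\eta}}$. The $j$-th derivative of the logarithm
in $x_i$ is a cumulant of order $j$ of a variable bounded by
$\beta\kappa/\sqrt n$. Hence
$|\partial_i^3f|\le C\kappa^3n^{-3/2}\eta^{-3}\log^2m$.

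Nazarov's inequality \cite{Naz,KOS,CCKnaz} states that
$\gamma(P^t)-\gamma(P)\le t(\sqrt{2\log m}+2)$ for $t>0$ and every polytope with
$m$ unit normals. Together with Theorem \ref{thm:classical} it gives
\[
\prob\{U\in P\}\le\gamma(P)+C\eta\sqrt{\log m}+\frac{C\kappa^3\log^2m}{\eta^3\sqrt n}.
\]
The matching lower bound follows by building $f$ from $P^{-2\eta}$ instead of $P$.
Taking $\eta^4=\kappa^3(\log m)^{3/2}/\sqrt n$ proves \eqref{eq:invariance}.
\end{proof}

\end{document}
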